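\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{nota}{Notation}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bN}{\mathbf N}
\newcommand{\DD}{\mathrm D}
\newcommand{\Ainf}{\mathbb A_{\inf}}
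\newcommand{\Acris}{\mathbb A_{\mathrm{cris}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hig}{\mathrm{Hig}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\et}{\text{\'et}}
\newcommand{\hsum}{\widehat{\bigoplus}}

\title{\textsc{Syntomic complexes with semistable coefficients\\ and $p$-adic nearby cycles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.}
We compare the Fontaine--Messing syntomic complex with $p$-adic nearby cycles for every semistable (resp.\ crystalline) $\ZZ_p$-local system on the generic fibre of a semistable (resp.\ smooth) $p$-adic formal scheme. The prime, the ramification and the spread of the weights are arbitrary. In twist $r$ the error is killed by $p^{r+a}a!$, where $a=\lfloor r/(p-1)\rfloor$, and this bound is optimal. For crystalline local systems over an unramified base we get a smaller bound, and no error at all if $r\leqslant p-2$. We also show that vanishing of Higgs cohomology extends the comparison beyond the range of degrees given by the Hodge--Tate weights.

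\section{Introduction}

Throughout, $p$ is any prime, $O_F=W(\kappa)$ for a perfect field $\kappa$ of characteristic $p$, and $K$ is a totally ramified extension of $F=O_F[1/p]$ of finite degree $e$. The syntomic approach to $p$-adic comparison theorems, which goes back to Fontaine and Messing \cite{FM}, rests on a local statement: in low degrees, $p$-adic nearby cycles can be recovered from filtered crystalline cohomology and its Frobenius. We prove this statement with arbitrary semistable coefficients and determine how much torsion is lost in it.

\subsection{$p$-adic nearby cycles}

For an integer $r\geqslant0$ put
\[
a(r)=\lfloor r/(p-1)\rfloor,\qquad c(r)=p^{a(r)}a(r)!,\qquad \ZZ_p(r)'=c(r)^{-1}\ZZ_p(r).
\]
Let $\fX$ be a $p$-adic formal $O_K$-scheme with generic fibre $X$, and let $\nu:X_{\et}\to\fX_{\et}$ be the projection, so that $\mathrm R\nu_*$ is the functor of nearby cycles. A map is a \emph{$p^N$-isomorphism} if $p^N$ kills its kernel and cokernel.

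For constant coefficients and small $r$, the period map from the syntomic complex to $\mathrm R\nu_*\ZZ/p^n(r)'$ was studied by Kato \cite{Ka87}, Kurihara \cite{Ku} and Tsuji \cite{Ts99}. In \cite{Ts96} Tsuji allowed coefficients coming from Fontaine--Laffaille modules over $O_F$. For semistable $\fX$, constant coefficients and any $r$, Colmez and Nizio{\l} \cite{CN} proved that the period map is a $p^N$-isomorphism in degrees $\leqslant r$, where $N$ depends in general on $e$, $p$ and $r$. For coefficients which vary over $\fX$, Abhinandan proved the following.

\begin{thm}[{\cite[Theorem 1.11]{Ab}}]\label{thm:abh}
Let $p\geqslant3$ and let $\fX$ be smooth over $O_F$. Let $\cE$ be a locally free Fontaine--Laffaille module on $\fX$ of level $[0,s]$, with $s\leqslant p-2$, and let $\LL$ be its local system. For $k\leqslant r-s-1$ the period map
\begin{equation}\label{eq:period}
\alpha^{\FM}_{r,n}:\mathcal H^k\big(\cS_n(\cE,r)\big)\longrightarrow \mathrm R^k\nu_*\LL/p^n(r)'
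\end{equation}
is a $p^N$-isomorphism, with $N=N(p,r,s)$.
\end{thm}

The proof in \cite{Ab} gives $N=32r+14s+3p(p-1)+4$. It goes through a local theorem \cite[Theorem 1.5]{Ab}, which concerns representations of finite height with free Wach module, after base change to $F(\zeta_{p^m})$.

\subsection{Semistable and crystalline coefficients}

We treat two cases together.
\begin{itemize}
\item[(st)] $\fX$ is semistable over $O_K$, with the log structure defined by its special fibre, and $\LL$ is a semistable $\ZZ_p$-local system on $X$. Crystals, prisms and differentials are logarithmic. We put $\varepsilon=0$.
\item[(cr)] $\fX$ is smooth over $O_K$, without log structure, and $\LL$ is a crystalline $\ZZ_p$-local system on $X$. We put $\varepsilon=1$.
\end{itemize}
After a Tate twist, the Hodge--Tate weights of $\LL$ lie in $[-s,0]$ for some $s\geqslant0$, where $\ZZ_p(1)$ has weight $1$. We assume this from now on. The filtered $F$-isocrystal of $\LL$ has a canonical lattice $\cE$, recalled in \S\ref{subsec:crystal}. It need not be locally free. In the situation of Theorem \ref{thm:abh} it is the given Fontaine--Laffaille module.

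\begin{thm}[Theorem \ref{thm:global}, Proposition \ref{prop:optimal}]\label{thm:A}
In both cases, for all $r\geqslant0$ and $n\geqslant1$, the map \eqref{eq:period} is a $p^N$-isomorphism for $k\leqslant r-s-\varepsilon$, and $p^N$ kills its kernel in the next degree, where
\[
N=r+v_p(c(r)).
\]
No smaller function of $p$ and $r$ has this property, in case \textup{(st)} for any $p$ and in case \textup{(cr)} for odd $p$.
\end{thm}

So $N\leqslant r+pr/(p-1)^2$, independently of $K$, $\fX$, $\LL$ and $s$. Over an unramified base, which includes the setting of Theorem \ref{thm:abh}, one can do better.

\begin{thm}[Theorem \ref{thm:global}]\label{thm:B}
In case \textup{(cr)} with $K=F$, the map \eqref{eq:period} is a $p^N$-isomorphism for $0\leqslant k\leqslant r-s-1$, where
\[
N=\Big\lfloor\frac{r-1}{p-1}\Big\rfloor+v_p(c(r)).
\]
In particular, it is an isomorphism in these degrees if $r\leqslant p-2$.
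\end{thm}

We do not determine the best exponent in Theorem \ref{thm:B}. Ours is at most $2v_p(c(r))$, and for $p\geqslant5$ any valid exponent is at least $v_p(c(r))$ (Proposition \ref{prop:lower}).

\subsection{Higgs cohomology and the range of degrees}

As a function of $r$ and $s$, the range $k\leqslant r-s-\varepsilon$ cannot be enlarged (Remark \ref{rem:range}). For a given $\LL$ it often can. Locally on $\fX$, let $\Hig^j$ be the derived reduction modulo a uniformiser of the graded de Rham complex
\[
\gr^j\cE_{\fX}\longrightarrow\gr^{j-1}\cE_{\fX}\otimes\Omega^1_{\fX/O_K}\longrightarrow\gr^{j-2}\cE_{\fX}\otimes\Omega^2_{\fX/O_K}\longrightarrow\cdots,
\]
for the integral Hodge filtration of \S\ref{subsec:higgs}.

\begin{thm}[Theorem \ref{thm:global}]\label{thm:C}
Suppose that $\Hig^{r-\varepsilon}$ has no cohomology in degrees $<m$, and that for $j>r-\varepsilon$ the complex $\Hig^j$ has none in degrees $\leqslant m$. Then \eqref{eq:period} is a $p^N$-isomorphism for all $k\leqslant m$, and $p^N$ kills its kernel for $k=m+1$, with $N=r+v_p(c(r))$.
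\end{thm}

The hypothesis always holds for $m=r-s-\varepsilon$. Proposition \ref{prop:converse} is a partial converse.

\begin{exm}
Let $\fX$ be a product of $g$ open modular curves of neat level prime to $p$. Let $\LL$ be the external product of the local systems $\mathrm{Sym}^wH^1$ of the universal elliptic curves, with $s=gw\leqslant p-2$. By the Kodaira--Spencer isomorphism, the graded de Rham complex of one factor has cohomology only in degree $0$ for $j=0$ and in degree $1$ for $j=w+1$. By the K\"unneth formula, $\Hig^j$ has cohomology at most in degree $j/(w+1)$. So in case (cr) the comparison holds for $k\leqslant(r-1)/(w+1)$, whatever $g$ is. Theorem \ref{thm:abh} requires $k\leqslant r-1-gw$, and so says nothing for $r\leqslant gw$.
\end{exm}

\begin{rem}
An extension of the local theorem of \cite{Ab} to all $K$, in degrees $\leqslant r-s$ for the log-syntomic complex, is anticipated in \cite[Remark 1.8]{Ab}, and the use of prismatic $F$-crystals is suggested in \cite[Remark 1.13]{Ab}. That paper also mentions unpublished work of Tsuji over $\overline F$ for large $p$.
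\end{rem}

\begin{rem}
There are related results for syntomic complexes defined by prismatic cohomology. Bhatt and Mathew \cite{BM} compared them integrally with nearby cycles, for constant coefficients and without log structure. Hauck \cite{Ha25} proved an integral comparison for $F$-gauges in vector bundles on smooth formal schemes over $\ZZ_p$, in the range given by the weights. He deduced a rational comparison with crystalline cohomology for all crystalline local systems in the proper case. For constant coefficients, the prismatic and Fontaine--Messing complexes agree rationally, and integrally for $r\leqslant p-2$, by \cite{AMMN}. Rational theories with coefficients are developed in \cite{ABSV,Ha26}.
\end{rem}

\subsection{Outline of the paper}

Sections \ref{sec:rings}--\ref{sec:etale} are local and \S\ref{sec:global} is global. In \S\ref{sec:rings} we study three cosimplicial rings attached to a Breuil--Kisin prism, and in \S\ref{sec:coeff} the modules over them attached to $\LL$. In \S\ref{sec:syntomic} we state the local theorem and factor the period map as
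\[
\Syn\xrightarrow{\ \gamma\ }\cZ'\xleftarrow{\ \sim\ }\cZ\xrightarrow{\ \rho\ }\RG_{\et},
\]
where $\cZ$ is a prismatic syntomic complex and $\gamma$ has an explicit inverse up to $p^rc(r)$. This is the only step in which torsion is lost. In \S\ref{sec:etale} we show that the cone of $\rho$ has no cohomology in low degrees. In case (cr) the last step is adapted from \cite{BM}. In case (st) we use a finer filtration, by the order of the pole along the special fibre, which gains one degree.

\begin{nota}
We write $[C\to C']$ for a mapping fibre. A subscript $n$ denotes reduction modulo $p^n$. Cosimplicial modules are identified with their cochain complexes, and $\DD^{\geqslant m}$ is the class of complexes with no cohomology in degrees $<m$. This class is stable under extensions, fibres, filtered colimits and derived limits. We fix $r$ and write $a=a(r)$ and $c=c(r)$.
\end{nota}

\section{Period rings}\label{sec:rings}

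\subsection{Setup and notations}

Fix a uniformiser $\varpi$ of $K$. Let $\fS_K=O_F[[u]]$, with $\varphi(u)=u^p$, and let $E$ generate the kernel of $\fS_K\to O_K$, $u\mapsto\varpi$. We normalise $E$ so that the Breuil--Kisin twist $\fS_K\{1\}$ has a basis $\sigma$ with $\varphi(\sigma)=\sigma/E$. Modulo $p$, the element $E$ is a unit multiple of $u^e$. Let $S_K$ be the $p$-adic completion of $\fS_K[E^{[i]}:i\geqslant0]$, where $x^{[i]}=x^i/i!$. Then $\varphi(E)/p$ is a unit of $S_K$.

A \emph{chart} is an affine $\operatorname{Spf}R$, \'etale over $\fX$, together with a $p$-completely \'etale map
\[
O_K\langle x_0,\dots,x_l,x_{l+1}^{\pm1},\dots,x_d^{\pm1}\rangle/(x_0\cdots x_l-\varpi)\longrightarrow R,
\]
where $l=0$ in case (cr). We fix a chart until \S\ref{sec:global}, and put $R_0=R/\varpi$. Set $u=x_0\cdots x_l$, and let $\fS$ be the $(p,u)$-complete, completely \'etale algebra over $O_F[x_0,\dots,x_l,x_{l+1}^{\pm1},\dots,x_d^{\pm1}]$ with $\fS/E=R$. It is regular and flat over $\fS_K$. Its Frobenius, given by $\varphi(x_i)=x_i^p$, is finite free, with basis the monomials with exponents in $[0,p-1]$. Put $S=\fS\widehat\otimes_{\fS_K}S_K$.

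We use two standard facts freely. A complete and completely flat module over a noetherian ring is flat. For a module with a quasi-nilpotent integrable (log) connection and a Griffiths transversal filtration, the \v Cech--Alexander complex and the de Rham complex are filtered quasi-isomorphic. The latter is the filtered Poincar\'e Lemma; see \cite[\S7]{BO}, \cite[\S6]{Ka89} and \cite{Ts96}.

\subsection{Three envelopes}

For $q\geqslant0$ let $P^q=\fS[[y_{ij}:0\leqslant i\leqslant d,\ 1\leqslant j\leqslant q]]$ be the completed (and, in case (st), exactified) product of $q+1$ copies of $\fS$. The $j$-th vertex $\fS\to P^q$ sends $x_i$ to $x_i(1+y_{ij})$, except that it sends $u$ to $u+y_{0j}$ in case (cr). We regard $P^q$ as an $\fS$-algebra through the $0$-th vertex. The Frobenius of $P^q$ is finite free and preserves the ideal $(y)$. Dropping $q$ from the notation, define
\[
A=P\{y/E\}^\wedge,\qquad B=P\otimes_{\varphi,P}A=P\{\varphi(y)/\varphi(E)\}^\wedge,\qquad D=S\langle y\rangle^\wedge .
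\]
The first two are prismatic envelopes, and $D$ is the completed divided power envelope of $P\to R$. All three are cosimplicial $\delta$-rings, and $A^\bullet$ is the \v Cech nerve of the (log) prism $(\fS,E)$. There are cosimplicial maps of $\delta$-$P$-algebras $A\leftarrow B\to D$, and the Frobenius of $A$ factors through $\varphi:A\to B$, $x\mapsto1\otimes x$. By \cite[Proposition 3.13, Corollary 2.39]{BS}, the rings $A$ and $B$ are flat over $\fS$, and
\begin{equation}\label{eq:BD}
D=B\widehat\otimes_{\fS_K}S_K,\qquad\text{hence}\qquad B/E^p=(\fS/E^p)\langle y\rangle^\wedge .
\end{equation}
A cosimplicial module over a cosimplicial ring is \emph{cartesian} if all its structure maps are base changes.

The description of $A/E$ in the next lemma is known; see \cite{Ti,MW}. The recursion in the proof is the one used in \cite{AKN}.

\begin{lem}\label{lem:basis}
The map $B\to A$ is injective. There is a topological $\fS$-basis $(g_\alpha)$ of $A$, indexed by multi-indices, such that the $f_\alpha=E^{|\alpha|}g_\alpha$ form a topological $\fS$-basis of $B$. Moreover $g_\alpha=(y/E)^{[\alpha]}$ in $A/E$, and $f_\alpha=y^{[\alpha]}$ in $B/E^p$.
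\end{lem}

\begin{proof}
For each variable $y$, put $z_0=Y=y/E$ and $z_{k+1}=-\delta(z_k)=(z_k^p-\varphi(z_k))/p$. For $i\geqslant1$ we have $\varphi^i(E)\varphi^i(Y)=\varphi^i(y)\in EA$, and $\varphi^i(E)$ has nonzero image in $O_K$. As $A/E$ is flat over $O_K$, this gives $\varphi^i(Y)\in EA$. Up to a power of $p$, the element $\varphi(z_k)$ is a polynomial without constant term in these $\varphi^i(Y)$. Hence $z_{k+1}=z_k^p/p$ in $A/E$. The $z_k$ generate $A$ topologically over $P$, so we get a surjection from $T=R\langle Y\rangle^\wedge$ onto $A/E$.

To invert it, let $\tilde Y\in W(T)$ have ghost components $(Y,0,0,\dots)$. This vector exists, because its $\delta$-coordinates are the iterates of $z\mapsto-z^p/p$ applied to $Y$. The $\delta$-map $P\to W(T)$ lifting $P\to R\subset T$ kills $y$, and sends $E$ to a vector whose $0$-th ghost component vanishes. So $E\tilde Y=y$ in $W(T)$, and the universal property of $P\{y/E\}$ gives the inverse $A/E\to T$.

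Now put $w_0=y$ and $w_{k+1}=\delta(E^{p^k})(1\otimes z_k)-\delta(w_k)$ in $B$. Suppose that $w_k$ maps to $E^{p^k}z_k\in A$. Then $\varphi(w_k)=\varphi(E)^{p^k}(1\otimes z_k)$, so
\[
pw_{k+1}=w_k^p-E^{p^{k+1}}(1\otimes z_k).
\]
Thus $w_{k+1}$ maps to $E^{p^{k+1}}z_{k+1}$, and $w_{k+1}=w_k^p/p$ in $B/E^p$. Take the monomials with exponents $<p$ in the $z_k$, and the same monomials in the $w_k$. After rescaling by the same elements of $\ZZ_p^\times$, they reduce to the $Y^{[\alpha]}$ and the $y^{[\alpha]}$ respectively. By flatness and completeness they are topological bases of $A$ and $B$. Injectivity follows.
\end{proof}

Let $u'$ be the image of $u$ under some vertex. Put $\eta=u'/u-1$ in case (st) and $\eta=u'-u$ in case (cr). Then $\eta\in(y)$ and
\begin{equation}\label{eq:lambda}
E(u')=E+\lambda\eta,\qquad\lambda\in\fS_K[[\eta]].
\end{equation}
We have $\lambda\in(u)$ in case (st). So $\lambda\in(p,u,\eta)$ under the following assumption, which will be removed in \S\ref{subsec:proof}:
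\begin{equation}\tag{$*$}\label{star}
\text{we are in case (st), or } e\geqslant2 .
\end{equation}

\begin{lem}\label{lem:PD}
The ideal $(p,u^p)\subset B$ is cosimplicial. Under \eqref{star}, the cosimplicial structure of $B/(p,u^p)=(\fS/(p,u^p))\langle y\rangle$ is the one induced by the divided power envelopes of the diagonal $P^\bullet\to\fS$.
\end{lem}

\begin{proof}
The first claim holds because $y^p\equiv\varphi(y)\in\varphi(E)B$ modulo $p$. Let $\mathfrak b\subset D$ be generated by $p$, $u^p$ and the $E^{[i]}$ with $i\geqslant p$. By \eqref{eq:BD}, both cosimplicial rings in question map isomorphically onto $D/\mathfrak b$ in each degree. So it suffices to show that $\mathfrak b$ is cosimplicial, that is, that $E(u')^{[i]}\in\mathfrak b$ for $i\geqslant p$.

This element is a sum of terms $E^{[i']}\lambda^{i''}\eta^{[i'']}$ with $i'+i''\geqslant p$. Since $\eta^p$ and $\lambda^p$ lie in $\mathfrak b$, only the terms with $i',i''<p$ need an argument. Let $\mathfrak n=(u)$ in case (st) and $\mathfrak n=(u,\eta)^2$ in case (cr). Then $E$ and $\lambda\eta$ lie in $(p)+\mathfrak n$, so these terms lie in $(p)+\mathfrak n^p\subset\mathfrak b$.
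\end{proof}

\subsection{Frobenius descent}

\begin{lem}\label{lem:frob}
Let $\fN$ be a cartesian $A^\bullet/p$-module such that $\fN^0$ is finitely generated and $u$-torsion free. Put $\varphi^*\fN=B\otimes_{\varphi,A}\fN$. Then $\fN\to\varphi^*\fN$ is a quasi-isomorphism. In case \textup{(st)}, so is $\fN\to u^{-i}\varphi^*\fN$ for $0\leqslant i\leqslant p-1$.
\end{lem}

\begin{proof}
Take $i=0$ in case (cr). The target is $u^{-i}P\otimes_{\varphi,P}\fN$, and this functor of $\fN$ is exact and commutes with limits. The ideal $(u)\subset A/p$ contains the $y$ and is cosimplicial. By completeness we may replace $\fN$ by $u^k\fN/u^{k+1}\fN$, which is a cosimplicial module over the constant ring $R_0=P/(p,u,y)$. The target becomes $\Pi\otimes_{\varphi,R_0}\fN$, where $\Pi=u^{-i}P\otimes_PP/(p,u^p,y^p)$.

In case (cr), $\Pi$ is the Amitsur complex of the finite free map $\varphi:R_0\to\fS/(p,u^p)$. In case (st), it is the standard complex of the diagonalisable group $\mu_p^{d+1}$ with values in $\Pi^0=\bigoplus R_0x^\beta$, where $\beta_k\in[-i,p-1-i]$ for $k\leqslant l$ and $\beta_k\in[0,p-1]$ for $k>l$. The only such $\beta$ divisible by $p$ is $0$. So in both cases $R_0\to\Pi$ is a resolution, and it remains one after tensoring with any $R_0$-module. We conclude by the Eilenberg--Zilber theorem.
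\end{proof}

\subsection{Period sheaves and fundamental exact sequences}\label{subsec:sheaves}

Let $U$ be the generic fibre of $\operatorname{Spf}R$. Let $U_\infty\to U$ be the affinoid perfectoid pro-\'etale cover obtained by adjoining compatible $p$-power roots of $x_0,\dots,x_d$, and let $U_\infty^\bullet$ be its \v Cech nerve. For a basis $\zeta^\flat$ of $\ZZ_p(1)$, put $\mu=[\zeta^\flat]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $t=\log[\zeta^\flat]$.

Let $V$ be affinoid perfectoid of characteristic $0$. A $\delta$-map $\fS\to\Ainf(V)$ sends each $x_i$ to a Teichm\"uller element. So a map of prisms $(\fS,E)\to(\Ainf(V),\xi)$ is the same as a map $V\to U_\infty$. Two systems of roots of $x_i$ differ by a system of roots of unity, whose Teichm\"uller lift is $1$ modulo $\xi$. It follows that
\begin{equation}\label{eq:points}
\operatorname{Hom}\big((A^q,E),(\Ainf(V),\xi)\big)=\operatorname{Hom}(V,U^q_\infty).
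\end{equation}
In particular we have cosimplicial maps $A^\bullet\to\Ainf(U_\infty^\bullet)$ and $D^\bullet\to\Acris(U_\infty^\bullet)$.

We write $\{r\}$ for the Breuil--Kisin twist \cite[\S2]{BL} of the prisms $(B,\varphi(E))$, $(D,p)$, $(\Ainf,\varphi(\xi))$ and $(\Acris,p)$, and $\varphi_r$ for the Frobenius of a module twisted by $\{r\}$. The module $B\{1\}$ has the basis $\sigma^*=1\otimes\sigma$, on which Frobenius acts by $1/\varphi(E)$. We have $\Ainf\{1\}=\mu^{-1}\Ainf(1)$. For crystalline prisms the twist $\{1\}$ has a functorial basis on which Frobenius acts by $1/p$, and we scale it to be $t^{-1}\otimes\zeta^\flat$ over $\Acris$. With this basis we identify $D\{r\}=D$ and $\Acris\{r\}=\Acris$. Then $\varphi_r=p^{-r}\varphi$ and $\Ainf\{r\}=(t/\mu)^r\Ainf\subset\Acris$.

On the pro-\'etale site of $U$ there are exact sequences, which we only use modulo $p^n$:
\begin{gather}
0\to\ZZ_p(r)\to\xi^r\Ainf\{r\}\xrightarrow{1-\varphi_r}\Ainf\{r\}\to0,\label{eq:AS}\\
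0\to\ZZ_p(r)'\to\Fil^r_p\Acris\xrightarrow{1-\varphi_r}\Acris\to0.\label{eq:FES}
\end{gather}
Here $\Fil^r_p=\Fil^r\cap\varphi^{-1}(p^r\Acris)$. The first sequence is checked modulo $p$ by Artin--Schreier theory. The second is \cite[5.3.6]{Fo} and \cite[Theorem A3.26]{Ts99}.

\section{Semistable local systems}\label{sec:coeff}

\subsection{Breuil--Kisin modules}

An \emph{analytic prismatic $F$-crystal} assigns compatibly to each (log) prism $(A,I)$ over $\fX$ a vector bundle on $\operatorname{Spec}A\smallsetminus V(p,I)$, together with an isomorphism with its Frobenius pullback away from $V(I)$.

\begin{thm}[{\cite{GR,DLMS1} in case (cr), \cite{DLMS2} in case (st)}]
\'Etale realisation is an equivalence from analytic prismatic $F$-crystals on $\fX$ to crystalline, resp.\ semistable, $\ZZ_p$-local systems on $X$.
\end{thm}

Let $\fM$ be the module of sections over $\operatorname{Spec}\fS\smallsetminus V(p,E)$ of the $F$-crystal of $\LL$. Let $M=\varphi^*\fM$, regarded as a submodule of $\fM[1/E]$ through Frobenius, and put $F^jM=M\cap E^j\fM$. The $\fS$-modules $\fM$ and $M$ are finite and reflexive. So $(p,u)$ is a regular sequence on them, and they are flat over $\fS_K$. After inverting $p$, the module $M/E$ with the image of $F^\bullet M$ is the filtered de Rham bundle of $\LL$ (see \cite[\S6]{In}). By reflexivity, our assumption on the weights therefore means that
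\begin{equation}\label{eq:height}
E^s\fM\subset M\subset\fM .
\end{equation}

Since $A$ is flat over $\fS$ through each vertex, $\fM_A=\fM\otimes_{\fS}A$ is a cartesian $A^\bullet$-module. Hence $M_B=\varphi^*\fM_A=M\otimes_{\fS}B$ is a cartesian $B^\bullet$-module. By Lemma \ref{lem:basis} it is a submodule of $\fM_A$, and its saturated Nygaard filtration (compare \cite{GL}) is
\begin{equation}\label{eq:nygaard}
\cN^j:=M_B\cap E^j\fM_A=\hsum_\alpha F^{j-|\alpha|}M\cdot f_\alpha .
\end{equation}
The $\cN^j$ are cosimplicial submodules, $\cN^j=M_B$ for $j\leqslant0$, and $\varphi(\cN^j)\subset\varphi(E)^jM_B$. The quotients $M_B/\cN^j\subset\fM_A/E^j$, for $j\geqslant0$, have no $p$-torsion. As $M/p$ and $\fM/p$ have no $E$-torsion, $M_B/p\to\fM_A/p$ is injective.

By the definition of the \'etale realisation, there is a Frobenius-equivariant isomorphism $\fM\otimes_{\fS}W(\widehat{\mathcal O}^\flat)\cong\LL\otimes W(\widehat{\mathcal O}^\flat)$ over $U_\infty$, compatible with descent data. The image of $\fM\otimes\Ainf$ is finitely generated and stable under $\varphi$, so the Witt components of its elements are power bounded. We obtain a cosimplicial map
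\[
\iota:\fM_A\longrightarrow(\LL\otimes\Ainf)(U_\infty^\bullet).
\]

\subsection{The filtered $F$-crystal}\label{subsec:crystal}

Let $\cD=M_B\widehat\otimes_BD=M_B\widehat\otimes_{\fS_K}S_K$. This is a $p$-torsion free cosimplicial module with a Frobenius. For $j\geqslant0$, the $P$-algebra map $D\to(A/E^j)[1/p]$ induces a cosimplicial map $\cD\to(\fM_A/E^j)[1/p]$. Let $\Fil^j\cD$ be its kernel, and put $\Fil^j\cD=\cD$ for $j<0$. The monomials $(y/E)^\alpha$ with $|\alpha|<j$ form a basis of a direct summand of $(A/E)[1/p]$ over $R[1/p]$. Therefore
\begin{equation}\label{eq:fil}
\Fil^j\cD^q=\hsum_\alpha\Fil^{j-|\alpha|}\cD^0\cdot y^{[\alpha]}.
\end{equation}

The same objects can be formed, locally, from a product of different charts. The statement about monomials then follows from the Hodge--Tate comparison \cite[Example 7.9]{BS}, so \eqref{eq:fil} still holds with respect to each vertex. Hence the modules $\cD^0$ glue to an $F$-crystal $\cE$ on the big (log) crystalline site of $\fX/O_F$, where $O_F$ has the trivial log structure. On a divided power thickening with ideal $J$ which maps to $\operatorname{Spec}S_n$, put
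\[
\Fil^j\cE_n=\textstyle\sum_iJ^{[i]}\cdot\Fil^{j-i}\cD^0\subset\cE_n .
\]
By \eqref{eq:fil}, this does not depend on the chart or on the map, and its value on $D^q_n$ is $\Fil^j\cD^q/p^n$. Thus $\Fil^j\cD/p^n$ is the \v Cech--Alexander complex computing $\RG_{\mathrm{cris}}(R_n,\Fil^j\cE_n)$. The map $\iota$ extends to a map
\[
\iota:\cD\longrightarrow(\LL\otimes\Acris)(U_\infty^\bullet)
\]
compatible with Frobenius and filtrations.

\begin{rem}
Suppose that $p>2$, $K=F$, and $\LL$ is attached to a locally free Fontaine--Laffaille module of level $[0,p-2]$. By \cite[Theorem A]{IKY}, that module is the crystal $\cE$, with $\cE(R)=M/E$ filtered by the image of $F^\bullet M$. This filtration is saturated, so it equals $\Fil^\bullet\cE(R)$. Our coefficients are therefore those of Theorem \ref{thm:abh} in that case.
\end{rem}

\subsection{Higgs complexes}\label{subsec:higgs}

Give $\cE(R)=M/E$ the image of the filtration $F^\bullet M$, and write $\gr^i$ for the graded pieces. Put $V_i=F^iM/F^{i+1}M$. This is an $R$-module without $p$-torsion, and there are exact sequences
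\begin{equation}\label{eq:V}
0\to V_{i-1}\xrightarrow{\ E\ }V_i\to\gr^i\to0 .
\end{equation}
The connection $\nabla:\cE(R)\to\cE(R)\otimes\Omega^1_{R/O_K}$ is the linear term of the stratification of $M_B$. By \eqref{eq:nygaard} it satisfies Griffiths transversality.

\begin{defi}
Put $\Hig^i=\big(\gr^{i-\bullet}\otimes_R\Omega^\bullet_{R/O_K},\gr\nabla\big)\otimes^{\mathrm L}_{O_K}\kappa$. We say that \emph{$\mathrm H(j,m)$ holds} if $\Hig^j\in\DD^{\geqslant m}$ and $\Hig^i\in\DD^{\geqslant m+1}$ for all $i>j$.
\end{defi}

This condition is preserved by \'etale localisation, and it implies $\mathrm H(j',m)$ for $j'\geqslant j$.

\begin{lem}\label{lem:always}
Condition $\mathrm H(j,j-s)$ holds for every $j$.
\end{lem}

\begin{proof}
By \eqref{eq:height} we have $F^{s+1}M\subset EM$. So $\gr^i=0$ for $i>s$, and $\gr^s\subset M/E$ has no $p$-torsion. The complex $\gr^{i-\bullet}\otimes\Omega^\bullet$ thus vanishes in degrees $<i-s$ and is torsion free in degree $i-s$. Hence $\Hig^i\in\DD^{\geqslant i-s}$.
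\end{proof}

\begin{lem}\label{lem:higgs}
Assume \eqref{star}, and put $G^i=(\cN^i/\cN^{i+1})/\varpi$. Multiplication by $E$ is a cosimplicial map $G^{i-1}\to G^i$, and its cone is an extension of $\Hig^i$ by $\Hig^{i-1}[-1]$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:basis}, the graded ring of $B$ for the filtration $B\cap E^iA$ is $R[E]\langle y\rangle$, with $E$ and the $y$ in degree $1$. By \eqref{eq:nygaard}, $\bigoplus_i\cN^i/\cN^{i+1}$ is the cartesian module over it with $0$-th term $\bigoplus_iV_i$. In this ring $R$ is constant and the $y$ are additive cocycles. By \eqref{eq:lambda} and \eqref{star}, the element $E$ becomes constant modulo $\varpi$.

So $\bigoplus_iG^i$ is the cobar complex of a graded comodule over the Hopf algebra $R_0[E]\langle y_0,\dots,y_d\rangle$, with primitive $y_k$. Let $\Omega=\bigoplus_kRy_k$, and let $\theta:V_i\to V_{i-1}\otimes\Omega$ be the linear term of the coaction. The divided power de Rham complex is a split resolution of the trivial comodule by cofree comodules. It identifies $G^i$, compatibly with $E$, with the Koszul complex $(V_{i-\bullet}\otimes\wedge^\bullet\Omega,\theta)/\varpi$.

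We have $\Omega/R\eta=\Omega^1_{R/O_K}$. If we kill $\eta$ and its divided powers, $E$ becomes constant even before reduction modulo $\varpi$. So the $\mathcal K^i=(V_{i-\bullet}\otimes\Omega^\bullet_{R/O_K},\theta)$ are complexes, and $E$ maps $\mathcal K^{i-1}$ to $\mathcal K^i$. By \eqref{eq:V} and \eqref{eq:BD}, this map is injective with cokernel $(\gr^{i-\bullet}\otimes\Omega^\bullet_{R/O_K},\gr\nabla)$. Its cone modulo $\varpi$ is therefore $\Hig^i$. The Koszul complex above is an extension of $\mathcal K^i/\varpi$ by $\eta\wedge\mathcal K^{i-1}/\varpi$, and the lemma follows.
\end{proof}

\section{Syntomic complexes and Breuil--Kisin modules}\label{sec:syntomic}

\subsection{Formulation of the main local result}

Let $b(r)=\max(0,\lfloor(r-1)/(p-1)\rfloor)$. We will see in Proposition \ref{prop:sandwich} that $p^b\varphi_r$ maps $\Fil^r\cD$ into $\cD$ for every integer $b\geqslant b(r)$.

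\begin{defi}
For $b\geqslant b(r)$ put
\[
\Syn^b=\big[\Fil^r\cD\xrightarrow{\ p^b(1-\varphi_r)\ }\cD\big].
\]
The pair $(p^b\iota,\iota)$ maps it to the \v Cech complex, for the cover $U_\infty$, of $\LL\otimes[\Fil^r_p\Acris\xrightarrow{1-\varphi_r}\Acris]$. By \eqref{eq:FES} we obtain the \emph{period map}
\[
\alpha^b_n:\Syn^b_n\longrightarrow\RG_{\et}(U,\LL/p^n(r)').
\]
\end{defi}

For $b=r$ these are the Fontaine--Messing complex, with differential $p^r-\varphi$, and the Fontaine--Messing period map, normalised as in \cite[\S3.1]{Ts99}. For $r\leqslant p-1$ one can take $b=0$, which gives the complex defined by the divided Frobenius.

\begin{thm}\label{thm:local}
Suppose that $\mathrm H(r-\varepsilon,m)$ holds, for instance that $m=r-s-\varepsilon$. If $p=2$ and \eqref{star} fails, suppose also that $\mathbb F_4\subset\kappa$. Let $b\geqslant b(r)$ and $N=b+v_p(c)$. Then $H^k(\alpha^b_n)$ is a $p^N$-isomorphism for $k\leqslant m$, and its kernel is killed by $p^N$ for $k=m+1$.
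\end{thm}

\begin{rem}
For $r\leqslant p-2$ and $b=0$ we have $N=0$, for every $K$. For connected $R$, the target of $\alpha^b_n$ is the Galois cohomology of $R[1/p]$ by \cite[Theorem 4.9]{Sc}, so the theorem also extends \cite[Theorem 1.5, Corollary 1.6]{Ab}. Those results allow other lattices. If one uses a Frobenius-stable lattice between $p^h\cE$ and $\cE$, with the induced filtration, there are maps in both directions between the two syntomic complexes with composites $p^h$. So $N$ increases by at most $h$.
\end{rem}

\subsection{Removing the divided powers}

The constant $c$ comes from the next lemma. Its proof uses Fontaine's presentation of $A_{\mathrm{cris}}$ \cite[\S5.2]{Fo}.

\begin{lem}\label{lem:c}
For $i\geqslant r$ we have $c\,\varphi(E)^{i-r}/i!\in\fS_K+pc\,S_K$.
\end{lem}

\begin{proof}
Let $\mathbf A=A_{\inf}(O_{\mathbb C_p})$, where $\mathbb C_p$ is the completed algebraic closure of $K$. It is faithfully flat over $\fS_K$ via $u\mapsto[\varpi^\flat]$, and $E\mathbf A=\xi\mathbf A$. Let $\Lambda=\sum_i\mathbf A\xi^{[i]}\subset\mathbf A[1/p]$. By faithful flatness it suffices to show that our element lies in $\mathbf A+pc\Lambda$.

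Put $z=\mu^{p-1}/p$. Both $\xi^p$ and $\mu^{p-1}$ are congruent to $\varphi(\xi)$ modulo $p$. So $\xi^p/p=z+w$, with $w\in\mathbf A\cap\xi\mathbf A[1/p]=\xi\mathbf A$. In particular $z^{[k]}\in\Lambda$ for all $k$. For $0\leqslant k'<p$, the element $\xi^{[pk+k']}$ is a unit multiple of $\xi^{k'}\sum_jz^{[k-j]}w^{[j]}$. By induction on $pk+k'$ we get $\Lambda=\sum_k\mathbf Az^{[k]}$.

Now $cz^{[k]}\in\mathbf A$ for $k\leqslant a$, so
\[
cE^{[i]}=x+c\sum_{k>a}x_kz^{[k]},\qquad x,x_k\in\mathbf A .
\]
For $k>a$ we have $(p-1)k>r$. Hence $x\in\mathbf A\cap E^r\mathbf A[1/p]=E^r\mathbf A$. Apply $\varphi(E)^{-r}\varphi$ to the equation. The term $x$ goes into $\mathbf A$. The sum goes into $pc\Lambda$, because $\varphi(z^{[k]})=\varphi(\xi)^{(p-1)k}z^{[k]}$ and $\varphi(\xi)\in p\Lambda$.
\end{proof}

Let $L$ be a $(p,u)$-adically complete flat $\fS_K$-module with a semilinear endomorphism $\varphi$. Let $L^r\supset E^rL$ be a submodule such that $L/L^r$ has no $p$-torsion and $\varphi(L^r)\subset\varphi(E)^rL$. Put
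\[
L_S=L\widehat\otimes_{\fS_K}S_K,\qquad\Fil^rL_S=\ker\big(L_S\to(L/L^r)[1/p]\big),
\]
and let $\varphi_r=\varphi(E)^{-r}\varphi$ on $L_S[1/p]$.

\begin{prop}\label{prop:sandwich}
The map $L\to L_S$ is injective, and $p^{b(r)}\varphi_r(\Fil^rL_S)\subset L_S$. Let $L'=L+cL_S$ and $\Fil^rL'=L'\cap\Fil^rL_S$. Then $\varphi_r(\Fil^rL')\subset L'$, and
\[
\big[L^r\xrightarrow{1-\varphi_r}L\big]\longrightarrow\big[\Fil^rL'\xrightarrow{1-\varphi_r}L'\big]
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
The ideals $\mathfrak c_k=\fS_K\cap p^kS_K$ are open and have zero intersection. By Chevalley's theorem they define the $(p,u)$-adic topology. By flatness, the kernel of $L\to L_S/p^k$ is $\mathfrak c_kL$. So $L\to L_S$ is injective, and its image is closed for the $p$-adic topology.

Every $x\in L_S$ is a sum $\sum_iE^{[i]}x_i$, with $x_i\in L$ tending $p$-adically to $0$. Let $\mathfrak a\subset\Fil^rL_S$ be the set of such sums over $i\geqslant r$. If $x\in\Fil^rL_S$ and $r\geqslant1$, then the sum over $i<r$ lies in $\frac1{(r-1)!}L^r$. For $i\geqslant r$ we have
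\begin{equation}\label{eq:phir}
\varphi_r(E^{[i]}x_i)=\frac{\varphi(E)^{i-r}}{i!}\varphi(x_i)\in\frac{p^{i-r}}{i!}L_S .
\end{equation}
The bound $v_p(i!)\leqslant(i-1)/(p-1)$, for $i\geqslant1$, now gives the second claim.

For $i<r$ we have $i<p(a+1)$, so $i!$ divides $c$ in $\ZZ_p$. Hence $L'=L+c\mathfrak a$ and $\Fil^rL'=L^r+c\mathfrak a$. As $L\cap\Fil^rL_S=L^r$, the inclusion identifies $\Fil^rL'/L^r$ with $Q=L'/L$. By \eqref{eq:phir} and Lemma \ref{lem:c},
\[
\varphi_r(c\mathfrak a)\subset L+pcL_S .
\]
So $\varphi_r$ maps $\Fil^rL'$ into $L'$, and it induces an endomorphism of $Q$ with image in $pQ$. The module $Q$ is a quotient of $L_S$ and a submodule of the separated module $L_S/L$. It is therefore $p$-adically complete and separated, and $1-\varphi_r$ is bijective on it.
\end{proof}

\subsection{Comparison with the Fontaine--Messing period map}\label{subsec:factor}

Using the basis $(\sigma^*)^{\otimes r}$, apply Proposition \ref{prop:sandwich} in each cosimplicial degree to $L=M_B$ and $L^r=\cN^r$. The submodule $\cD'=M_B\{r\}+c\cD$ of $\cD\{r\}=\cD$ is cosimplicial, and we get a quasi-isomorphism of $p$-torsion free complexes
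\[
\cZ:=\big[\cN^r\{r\}\xrightarrow{1-\varphi_r}\cN^0\{r\}\big]\xrightarrow{\ \sim\ }\cZ':=\big[\Fil^r\cD'\xrightarrow{1-\varphi_r}\cD'\big].
\]
The map $\iota$ and the sequence \eqref{eq:AS} define $\rho_n:\cZ_n\to\RG_{\et}(U,\LL/p^n(r))$. Since $c\cD\subset\cD'\subset\cD$, there are maps of complexes
\begin{equation}\label{eq:betagamma}
\gamma=(p^bc,c):\Syn^b\to\cZ',\qquad\beta=(1,p^b):\cZ'\to\Syn^b,\qquad\beta\gamma=p^bc,\quad\gamma\beta=p^bc .
\end{equation}

\begin{prop}\label{prop:factor}
Under $\cZ\simeq\cZ'$ and the isomorphism $c:\ZZ_p(r)'\to\ZZ_p(r)$, we have $\alpha^b_n=\rho_n\circ\gamma$.
\end{prop}

\begin{proof}
Put $\mathbb A'=\Ainf\{r\}+c\Acris$. Apply Proposition \ref{prop:sandwich} to $L=\Ainf(V)$ and $L^r=E^rL$, for $V$ affinoid perfectoid over $U_\infty$. Together with \eqref{eq:AS}, it shows that $[\Fil^r\mathbb A'\xrightarrow{1-\varphi_r}\mathbb A']$ is a resolution of $\ZZ_p(r)$. The map $\iota$ sends $\cD'$ into $\LL\otimes\mathbb A'$, and so extends $\rho_n$ to $\cZ'_n$. Its composite with $\gamma$ is $(p^bc\,\iota,c\,\iota)$. This is $(p^b\iota,\iota)$ followed by
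\[
(c,c):[\Fil^r_p\Acris\to\Acris]\longrightarrow[\Fil^r\mathbb A'\to\mathbb A'],
\]
and the last map lifts $c:\ZZ_p(r)'\to\ZZ_p(r)$ to the resolutions.
\end{proof}

\section{Syntomic complexes and \'etale cohomology}\label{sec:etale}

The remaining step involves no loss of torsion.

\begin{prop}\label{prop:integral}
Assume \eqref{star} and $\mathrm H(r-\varepsilon,m)$. Then the cone of $\rho_n$ lies in $\DD^{\geqslant m+1}$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:local}}\label{subsec:proof}

Assume first \eqref{star}. By Proposition \ref{prop:integral}, $H^k(\rho_n)$ is bijective for $k\leqslant m$ and injective for $k=m+1$. By \eqref{eq:betagamma}, the reduction of $\gamma$ modulo $p^n$ induces a $p^N$-isomorphism in every degree. We conclude by Proposition \ref{prop:factor}.

There remains case (cr) with $e=1$. Let $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. Base change to $K(\varpi^{1/\ell})$ replaces $\fS$ by $\fS[u^{1/\ell}]$, and it replaces $\fM$, $F^jM$ and $\Fil^j\cD^0$ by their scalar extensions. So $\Hig^j$ does not change, and the theorem holds after this base change. The group $\mu_\ell$, of order prime to $p$, acts on the new complexes, compatibly with the period map. On \'etale cohomology its invariants are the original groups. The same is true for the cohomology of $\Fil^j\cD/p^n$, hence for that of $\Syn^b_n$. Indeed, this can be checked on filtered de Rham complexes, and the invariant differential forms on $\fS[u^{1/\ell}]$ are those of $\fS$. Thus the original map on cohomology is a direct summand of the new one. \qed

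\medskip
We now prove Proposition \ref{prop:integral}. We assume \eqref{star} for the rest of this section.

\subsection{The Nygaard filtration}

Let $\cL$ be a cartesian $B^\bullet$-module with $\cL^0$ free of rank one.

\begin{lem}\label{lem:complete}
The derived limit over $j$ of the complexes $(\cN^j\otimes_B\cL)/p$ is zero.
\end{lem}

\begin{proof}
Let $L=(M_B\otimes\cL)/p=\hsum_\alpha L^0f_\alpha$. By \eqref{eq:height} and \eqref{eq:nygaard}, its Nygaard completion is $\widehat L=\prod_\alpha L^0f_\alpha$. We must show that $L\to\widehat L$ is a quasi-isomorphism. Both sides are termwise $u$-adically complete. By Lemma \ref{lem:PD} we may pass to the graded pieces of the $u^p$-adic filtration. By Lemma \ref{lem:basis}, the map on such a piece $\bar L$ is
\[
\textstyle\bigoplus_\alpha\bar L^0y^{[\alpha]}\longrightarrow\prod_\alpha\bar L^0y^{[\alpha]}.
\]
The module $\bar L$ is cartesian over $B/(p,u^p)$. By Lemma \ref{lem:PD}, it is the \v Cech--Alexander complex of a quasi-nilpotent (log) connection on $\bar L^0$ over $\fS/p$. By the filtered Poincar\'e Lemma, the subcomplex $|\alpha|\geqslant k$ is quasi-isomorphic to $\bar L^0\otimes\Omega^{\geqslant k}_{\fS}$, which is zero for $k>d+1$. So $\bar L$ maps quasi-isomorphically to its quotients by these subcomplexes, and hence to their limit.
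\end{proof}

The next statement is an analogue, with coefficients and log structure, of the $F$-smoothness of regular rings in \cite{BM}.

\begin{prop}\label{prop:key}
If $\mathrm H(j,m)$ holds, then the cone of $(\cN^j\otimes\cL)/p\to(E^j\fM_A\otimes\cL)/p$ lies in $\DD^{\geqslant m+1}$.
\end{prop}

\begin{proof}
Filter the source by the $\cN^i$ and the target by the $E^i\fM_A$, for $i\geqslant j$. Both filtered complexes are complete, the first by Lemma \ref{lem:complete}. As $\mathrm H(j,m)$ implies $\mathrm H(i,m)$, it suffices to treat the map $\cN^j/\cN^{j+1}\to E^j\fM_A/E^{j+1}\fM_A$, twisted by $\cL$ and reduced modulo $p$. The ring $B$ acts on both sides through the constant ring $R$, over which $\cL$ is trivial. So we may drop $\cL$. Both sides are flat over $O_K$, so we may reduce modulo $\varpi$ instead of $p$. It remains to show that
\begin{equation}\label{eq:graded}
\operatorname{Cone}\big(G^j\to E^j\fM_A\otimes_AA/(p,u)\big)\in\DD^{\geqslant m+1}.
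\end{equation}
By \eqref{eq:lambda} and \eqref{star} we have $E(u')/E\equiv1$ modulo $(p,u)A$. So multiplication by $E^{j-i}$ is a cosimplicial map from $G^i$ to the target of \eqref{eq:graded}. Since $F^iM=E^i\fM$ for $i\geqslant s$, formula \eqref{eq:nygaard} identifies this target with the colimit of $G^j\xrightarrow{E}G^{j+1}\xrightarrow{E}\cdots$. By Lemma \ref{lem:higgs} and $\mathrm H(j,m)$, the cone of each transition map lies in $\DD^{\geqslant m+1}$.
\end{proof}

\subsection{Inverting $u$}

By d\'evissage it suffices to prove Proposition \ref{prop:integral} for $n=1$. Put
\[
\bN^j=\cN^j\{r\}/p,\qquad\fN=(E^r\fM_A\otimes_BB\{r\})/p .
\]
We regard these as submodules of $\fN[1/u]$. We have $\bN^r\subset\fN$ and $\bN^r[1/u]=\bN^0[1/u]$. The Frobenius $\varphi_r$ maps $\fN$ to $\bN^0$ and identifies $\bN^0$ with $\varphi^*\fN$. So Lemma \ref{lem:frob} applies to it. The following is the usual \'etale comparison; compare \cite[\S9]{BS}.

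\begin{lem}\label{lem:etale}
The map $\rho_1$ extends to a quasi-isomorphism
\[
C:=\big[\bN^0[1/u]\xrightarrow{1-\varphi_r}\bN^0[1/u]\big]\xrightarrow{\ \sim\ }\RG_{\et}(U,\LL/p(r)).
\]
\end{lem}

\begin{proof}
Since $\varphi_r$ vanishes on $\fN[1/u]/\bN^0[1/u]$, we may replace $\bN^0$ by $\fN$. Fix $q$. Let $\Lambda_\infty$ be the perfection of $A^q/p$ and let $\widehat\Lambda_\infty$ be its $u$-adic completion. Then $W(\widehat\Lambda_\infty)$ is the perfection of the prism $A^q$. By \eqref{eq:points} we have $\widehat\Lambda_\infty[1/u]=\widehat{\mathcal O}^\flat(U^q_\infty)$. The map $\iota$ identifies the base change of the \'etale $\varphi$-module $\fN^q[1/u]$ to this ring with $(\LL(r)\otimes\widehat{\mathcal O}^\flat)(U_\infty^q)$.

Base change to $\Lambda_\infty$ is the colimit along $\varphi_r$, so it does not change the fibre of $1-\varphi_r$. For large $k$ we have $\varphi_r(u^k\fN^q)\subset u^{k+1}\fN^q$. Then $1-\varphi_r$ is bijective on the base change of $u^k\fN^q$ to each stage of the perfection, hence on its base change to $\Lambda_\infty$, and likewise on its base change to $\widehat\Lambda_\infty$. The quotients by these two lattices are equal. So completion does not change the fibre either.

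By the Artin--Schreier sequence and the acyclicity of $\widehat{\mathcal O}^\flat$-vector bundles on affinoid perfectoids, the fibre is $\RG(U_\infty^q,\LL/p(r))$. We conclude by descent along $U_\infty\to U$.
\end{proof}

We now filter $C$ by subcomplexes $\cZ_1=C_0\subset C_1\subset\cdots$ with union $C$, and show that $C_h/C_{h-1}\in\DD^{\geqslant m+1}$ for all $h\geqslant1$. This will prove Proposition \ref{prop:integral}.

\subsection{The semistable case}\label{subsec:st}

Here $u'/u$ is a unit, so $u^{-h}B$ is a cartesian module. Put
\[
C_h=\big[u^{-h}\bN^r\xrightarrow{1-\varphi_r}u^{-ph}\bN^0\big].
\]
Lemma \ref{lem:frob}, applied to $u^{1-h}\fN$ with $i=0$ and $i=p-1$, shows that $u^{1-ph}\bN^0/u^{p-ph}\bN^0$ is acyclic. Hence the projection
\[
u^{-ph}\bN^0/u^{p-ph}\bN^0\longrightarrow u^{-ph}\bN^0/u^{1-ph}\bN^0
\]
is a quasi-isomorphism. Since $h\leqslant ph-1$, it kills the image of the inclusion of $u^{-h}\bN^r$. So $C_h/C_{h-1}$ is quasi-isomorphic to the fibre of $\varphi_r$ alone. Applying Lemma \ref{lem:frob} again, we get
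\begin{equation}\label{eq:Ch}
C_h/C_{h-1}\simeq\Big[\frac{u^{-h}\bN^r}{u^{1-h}\bN^r}\to\frac{u^{-h}\fN}{u^{1-h}\fN}\Big]\simeq\Big[\frac{u^{1-h}\fN}{u^{1-h}\bN^r}\to\frac{u^{-h}\fN}{u^{-h}\bN^r}\Big].
\end{equation}
Both terms on the right lie in $\DD^{\geqslant m+1}$, by Proposition \ref{prop:key} with $j=r$ and $\cL=u^{1-h}B\{r\}$ or $u^{-h}B\{r\}$. So the fibre does too. \qed

\subsection{The crystalline case}

Here we follow the method of \cite[\S5]{BM}. The ideal $I=\varphi(E)B$ is cartesian, and it is generated by $E^p$ modulo $p$. Thus $I\bN^j\subset\bN^{j+p}$. Put
\[
W_h=I^{-h}\bN^{r+h(p-1)},\qquad W_h'=I^{1-h}\bN^{r-1+(h-1)(p-1)},\qquad C_h=\big[W_h\xrightarrow{1-\varphi_r}I^{-h}\bN^0\big].
\]
For $h\geqslant1$ we have $W_{h-1}\subset W'_h\subset W_h\subset E^{-h}\fN$. The union of the $C_h$ is $C$, because $I^{-k}\bN^0\subset I^{-h}\bN^{p(h-k)}\subset W_h$ for large $h$. By $\mathrm H(r-1,m)$ and Proposition \ref{prop:key}, both $E^{-h}\fN/W_h$ (for $h\geqslant0$) and $E^{-h}\fN/W_h'$ (for $h\geqslant1$) lie in $\DD^{\geqslant m+1}$. Consider the two maps
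\[
1,\ \varphi_r:\ W_h/W_{h-1}\longrightarrow I^{-h}\bN^0/I^{1-h}\bN^0 .
\]
By Lemma \ref{lem:frob}, the fibre of $\varphi_r$ is $[E^{1-h}\fN/W_{h-1}\to E^{-h}\fN/W_h]$, which lies in $\DD^{\geqslant m+1}$. So $H^k(\varphi_r)$ is bijective for $k<m$ and injective for $k=m$. The map $1$ factors through
\[
W_h/W'_h\simeq\big[E^{-h}\fN/W'_h\to E^{-h}\fN/W_h\big]\in\DD^{\geqslant m+1},
\]
so it is zero on $H^k$ for $k\leqslant m$. Hence $H^k(1-\varphi_r)$ is also bijective for $k<m$ and injective for $k=m$. This says that $C_h/C_{h-1}\in\DD^{\geqslant m+1}$. \qed

\section{$p$-adic nearby cycles}\label{sec:global}

\subsection{A global result}

Let $\pi$ be the projection from the (log) crystalline topos of $\fX_n$ to the \'etale topos. The syntomic complex with coefficients in $\cE$ is
\[
\cS_n(\cE,r)=\big[\mathrm R\pi_*\Fil^r\cE_n\xrightarrow{\ p^r-\varphi\ }\mathrm R\pi_*\cE_n\big].
\]
Evaluate on the (log) divided power thickenings $\Acris/p^n$, apply $(p^r\iota,\iota)$, and use \eqref{eq:FES}. This defines the Fontaine--Messing period map
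\[
\alpha^{\FM}_{r,n}:\cS_n(\cE,r)\longrightarrow\mathrm R\nu_*\LL/p^n(r)',
\]
as in \cite[\S3.1]{Ts99} and \cite[\S8.2]{Ab}. On derived sections over a chart it is $\alpha^r_n$.

\begin{thm}\label{thm:global}
\textup{(i)} Suppose that $\fX$ is covered by charts satisfying $\mathrm H(r-\varepsilon,m)$; this holds for $m=r-s-\varepsilon$. Let $N=r+v_p(c)$. Then $\mathcal H^k(\alpha^{\FM}_{r,n})$ is a $p^N$-isomorphism for $k\leqslant m$, and its kernel is killed by $p^N$ for $k=m+1$.

\textup{(ii)} In case \textup{(cr)} with $K=F$, the map $\mathcal H^k(\alpha^{\FM}_{r,n})$ is a $p^{b(r)+v_p(c)}$-isomorphism for $k\leqslant r-s-1$.
\end{thm}

\begin{proof}
The statements are \'etale local, so we may assume $\mathbb F_4\subset\kappa$ if $p=2$. Part (i) follows from Lemma \ref{lem:always} and Theorem \ref{thm:local} with $b=r$, by sheafification.

In (ii), a chart $R$ is smooth over $O_F$. By the filtered Poincar\'e Lemma, $\Fil^r\cD/p^n$ is quasi-isomorphic to $\Fil^{r-\bullet}\cE_n(R)\otimes\Omega^\bullet_{R/O_F}$. For $j>s$ the image of $\Fil^j\cD^0$ in $M/E$ is zero, because $F^jM\subset EM$ and $M/E$ has no $p$-torsion. So $\Fil^r\cD/p^n\in\DD^{\geqslant r-s}$, and for every $b\geqslant b(r)$ we get
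\begin{equation}\label{eq:unram}
H^{k-1}(\cD/p^n)\xrightarrow{\ \sim\ }H^k(\Syn^b_n)\qquad(k\leqslant r-s-1).
\end{equation}
The composite of this map with $\alpha^b_n$ does not depend on $b$. Now apply Theorem \ref{thm:local} with $b=b(r)$.
\end{proof}

\subsection{Optimality}

We consider first the constant and then the range of degrees.

\begin{prop}\label{prop:optimal}
Let $r\geqslant1$, $N=r+v_p(c)$ and $\LL=\ZZ_p(\varepsilon-r)$, so that $r-s-\varepsilon=0$. In case \textup{(cr)}, assume that $p>2$ and $\mu_{p^N}\subset K$. Then $\mathcal H^0(\alpha^{\FM}_{r,N})$ is zero, while its target is isomorphic to $\ZZ/p^N$.
\end{prop}

\begin{proof}
Here $\cD=D$, $\Fil^r\cD=\Fil^\varepsilon D$ and $\varphi_r=p^{-\varepsilon}\varphi_D$. The complex $\cZ$ is the one attached to the trivial local system and the twist $\varepsilon$. We have
\[
\cZ\subset\cZ'\subset\mathcal Y:=\big[\Fil^\varepsilon D\xrightarrow{1-p^{-\varepsilon}\varphi}D\big].
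\]
Since $c(\varepsilon)=1$, Proposition \ref{prop:sandwich} for the twist $\varepsilon$ shows that $\cZ\to\mathcal Y$ is a quasi-isomorphism. So the period map factors through $(p^rc,c):\Syn^r\to\mathcal Y$. In degree $0$ this map vanishes modulo $p^N$.
\end{proof}

\begin{prop}\label{prop:lower}
Let $p\geqslant5$ and $r\geqslant p-1$. In Theorem \ref{thm:global}\,\textup{(ii)} the exponent cannot be taken smaller than $v_p(c)$, even for $\LL=\ZZ_p$.
\end{prop}

\begin{proof}
Let $\fX$ be the split formal torus of dimension $r-2$, and let $n=v_p(c)$. The form $\omega=d\log x_1\wedge\dots\wedge d\log x_{r-2}$ is a section of order $p^n$ of $\mathcal H^{r-2}(\Omega^\bullet_{\fX}/p^n)\cong W_n\Omega^{r-2}_{\fX_\kappa}$. By \eqref{eq:unram} this sheaf is $\mathcal H^{r-1}(\cS_n(\cE,r))$. In $D^\bullet$, the class of $\omega$ is represented up to sign by the cup product of the cocycles $\log(1+y_{i1})$. The image of this product in $\Acris(U_\infty^\bullet)$ is a cocycle $\chi$ with values in $\ZZ_pt^{r-2}$. So, up to sign, the period of $\omega$ is the image of the class of $(0,1\otimes\chi)$ under the multiplication map
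\[
[\Fil^2_p\Acris\xrightarrow{1-\varphi_2}\Acris]\otimes\ZZ_pt^{r-2}\longrightarrow[\Fil^r_p\Acris\xrightarrow{1-\varphi_r}\Acris].
\]
As $c(2)=1$, this map is the inclusion $\ZZ_p(r)\subset\ZZ_p(r)'$, which is zero modulo $p^n$. Hence $\omega$ lies in the kernel of the period map.
\end{proof}

\begin{rem}\label{rem:range}
In degree $r-s-\varepsilon+1$ there is in general no bound independent of $n$. Take $R=\ZZ_p$ and $\LL=\ZZ_p(\varepsilon-r)$, so that this degree is $1$. The group $H^1(\mathbb Q_p,\ZZ/p^n(\varepsilon))$ contains $(\ZZ/p^n)^2$, but the image of the period map is cyclic. In case (cr) this is because $\Syn^r_n\simeq\ZZ/p^n[-1]$. In case (st) it is because $\mathcal Y_n\simeq[\ZZ/p^n\xrightarrow{0}\ZZ/p^n]$, as Frobenius is locally nilpotent on the maximal ideal of each $D^q/p$.
\end{rem}

Finally, the condition on $\Hig^r$ in Proposition \ref{prop:integral} cannot be dropped. Recall that $\rho_n=\alpha^0_n$ when $r\leqslant p-2$.

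\begin{prop}\label{prop:converse}
In case \textup{(st)}, suppose that $l=0$, that $\LL$ is crystalline and that the $\gr^i$ have no $p$-torsion. If $\mathrm H(r,m)$ holds, then $H^m(\Hig^r)$ embeds in $H^{m+1}(\operatorname{Cone}\rho_1)$.
\end{prop}

\begin{proof}
In the notation of \S\ref{subsec:st} we have $C/C_1\in\DD^{\geqslant m+1}$, so $H^{m+1}(C_1/C_0)$ embeds in $H^{m+1}(C/C_0)$. By \eqref{eq:Ch}, $C_1/C_0$ is the fibre of the composite
\[
u^{-1}\bN^r/\bN^r\twoheadrightarrow G^r\to u^{-1}\fN/\fN .
\]
By \eqref{eq:graded}, the fibre of the second map lies in $\DD^{\geqslant m+2}$. So $H^{m+1}(C_1/C_0)=H^{m+1}(Q)$, where $Q$ is the kernel of the first map.

Let $M_0=M/(p,u)$, with the image filtration. By \eqref{eq:nygaard} and the assumption on the $\gr^i$, the kernel $Q$ is the subcomplex $\bigoplus_\alpha u^{-1}F^{r+1-|\alpha|}M_0\,y^{[\alpha]}$ of $u^{-1}\bN^0/\bN^0$. By Lemma \ref{lem:PD} and the filtered Poincar\'e Lemma,
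\[
Q\simeq\big[F^{r+1}(M_0\otimes\Omega^\bullet_{R/O_K})\xrightarrow{\ \nabla_{u\partial_u}-1\ }F^r(M_0\otimes\Omega^\bullet_{R/O_K})\big].
\]
Since $\LL$ is crystalline, its connection has no pole along $u=0$, so $\nabla_{u\partial_u}$ vanishes on $M_0$. Hence $Q\simeq\Hig^r[-1]$.
\end{proof}

\end{document}
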